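\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bE}{\mathbf E}
\newcommand{\db}{\bar\partial}
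\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}

\title{Bismut Hermitian-Einstein metrics and stable vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C55, 53C25, 53C07, 32G05}
\keywords{Bismut Hermitian-Einstein metrics; pluriclosed metrics; Hitchin-Kobayashi correspondence.}

\begin{document}

\begin{abstract}
We prove a Hitchin-Kobayashi correspondence for Bismut Hermitian-Einstein (BHE) metrics. To every holomorphic vector bundle $E$ on a projective space we attach a compact $2$-connected pluriclosed manifold, and we show that it admits a BHE metric if and only if $E$ is polystable. No symmetry of the metric is assumed. The proof rests on a general obstruction for bundles with Lie group fibres over Fano manifolds, and on an existence theorem for frame bundles of stable bundles over BHE manifolds. We deduce that Kuranishi spaces of BHE manifolds have arbitrary singularities. We also construct BHE structures which are not Bismut-flat and whose Riemannian metric is homogeneous, including one on $S^2\times S^3\times S^3$.
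\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected Hermitian manifold $(M,g,J)$, and put $\omega=g(J\cdot,\cdot)$ and $\cH=-d^c\omega$. There are two metric connections $\nabla^\pm=\nabla^{LC}\pm\frac12g^{-1}\cH$ with torsion $\pm\cH$, and $\nabla^+$ is the Bismut connection. We write $\rho^B$ for its Ricci form. The metric is \emph{Bismut Hermitian-Einstein} (\emph{BHE}) when
\[
dd^c\omega=0,\qquad \rho^B=0.
\]
These metrics are the counterpart of Calabi-Yau metrics in pluriclosed geometry. By \cite[Prop.~2.6]{GFJS} and \cite[Prop.~2.6]{ABLS}, every BHE metric has a potential $f\in C^\infty(M)$ with
\begin{equation}\label{soliton}
\mathrm{Ric}_g+\nabla^2f=\tfrac14\cH^2,\qquad \delta\cH+\imath_{\nabla f}\cH=0,
\end{equation}
where $\cH^2(U,U)=\sum_{i,j}\cH(U,e_i,e_j)^2$. Moreover, if $\vartheta$ is the Lee form, then $V\coloneqq\frac12(\vartheta^\sharp-\nabla f)$ and $JV$ are $\nabla^+$-parallel holomorphic Killing fields.

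\smallskip

The basic problem is to decide which pluriclosed manifolds with $c_1=0$ admit a BHE metric. Garcia-Fern\'andez, Jordan and Streets \cite{GFJS} showed that some do not, by finding an obstruction in the slope stability of a holomorphic Courant algebroid. This suggests that existence is governed by an algebraic stability condition.

The classical non-K\"ahler solutions are the Bismut-flat ones, which are modelled on compact Lie groups with Samelson's complex structures \cite{Sa,WYZ}. On a complex manifold which carries a Bismut-flat metric, all BHE metrics are Bismut-flat \cite{Ba,BP}, and there are similar rigidity results for compact homogeneous complex manifolds \cite{Ba,La}. The first compact examples which are not locally products of Bismut-flat and K\"ahler factors were found recently, in complex dimension three. They are the orthotoric examples of Apostolov, Lahdili and Lee \cite{ALL}, the examples obtained by gluing in \cite{ALLR}, and the cohomogeneity one examples of Podest\`a and Raffero \cite{PR}. Obstructions of Futaki and Matsushima type were also given in \cite{ALL}.

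\smallskip

In this work we solve the existence problem on a class of manifolds parametrized by all holomorphic vector bundles on projective spaces. Recall that a vector bundle is \emph{polystable} if it is a direct sum of slope stable bundles of the same slope. Recall also that the complexification of a compact Lie group $K$ of even rank acts holomorphically on $K$ with any Samelson complex structure.

\begin{MainTheorem}
For every $n\geq2$ there is a compact $2$-connected BHE manifold $M_n$, with a holomorphic submersion $\pi:M_n\to\PP^n$, which has the following property.

Let $E$ be a holomorphic vector bundle of rank $r\geq2$ on $\PP^n$. Let $K=\SU(r)$ if $r$ is odd and $K=\SU(r)\times\SU(r)$ if $r$ is even, endowed with a Samelson complex structure which is orthogonal for the Killing form. Let $M_E\to M_n$ be the holomorphic bundle with fibre $K$ associated with the $\mathrm{SL}(r,\C)$-bundle $\pi^*E\otimes(\pi^*\det E)^{-1/r}$. Then:
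\begin{enumerate}[$(1)$]
\item $M_E$ is a compact $2$-connected complex manifold, so that $c_1(M_E)=0$, and it admits pluriclosed metrics;
\item $M_E$ admits a BHE metric if and only if $E$ is polystable.
\end{enumerate}
\end{MainTheorem}

Thus the existence problem for BHE metrics contains the stability problem for vector bundles. In (2) the metric ranges over all Hermitian metrics on $M_E$, with no condition on its symmetries or its cohomology class. The role of $M_n$ is to remove the automorphisms of $\PP^n$. The metrics we construct have small fibres over $M_n$, and we do not determine all the Aeppli classes which contain a BHE metric.

The two implications come from two more general results. We call \emph{Samelson bundle} the bundle with fibre $K$ associated with a holomorphic principal $K^\C$-bundle (see Section \ref{sec:samelson}). The first result says that every BHE metric on such a bundle has a large non-abelian symmetry, which is not holomorphic.

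\begin{introthm}\label{A}
Let $X$ be a Fano manifold and let $\pi:M\to X$ be a Samelson bundle associated with a holomorphic principal bundle $\cP$. Suppose that $b_1(M)=0$ and that $g$ is a BHE metric on $M$. Then the tangent spaces to the fibres are spanned by $\nabla^+$-parallel vector fields, and $\pi$ is a Riemannian submersion onto a Hermitian metric $g_X$. Every vector bundle associated with $\cP$ by an irreducible representation admits a Hermitian-Einstein metric with respect to $g_X$. In particular, if $b_2(X)=1$, these bundles are polystable.
\end{introthm}

The second result produces new BHE manifolds from a given one. Here stability refers to the Gauduchon metric in the conformal class, and the group $\Gamma$ may be trivial.

\begin{introthm}\label{B}
Let $X$ be a compact BHE manifold and let $\Gamma$ be a finite group of holomorphic isometries which fixes no non-zero $\nabla^-$-parallel vector field. Let $E_1,\dots,E_s$ be holomorphic bundles on $X$ of ranks $r_1,\dots,r_s$, each of which is a direct sum of stable bundles with trivial determinant. Suppose that $E=\bigoplus E_j$ satisfies $\gamma^*E\cong E$ for all $\gamma\in\Gamma$, and $c_2(E)=0$ in Bott-Chern cohomology. Suppose that $K=\prod\SU(r_j)$ has even rank, and give it a Samelson complex structure which is orthogonal for the trace form. Then the Samelson bundle associated with $E_1,\dots,E_s$ admits BHE metrics.
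\end{introthm}

The construction of $M_n$ starts from explicit solutions, which show that the rigidity of homogeneous BHE manifolds fails when the transitive group is only required to act by isometries.

\begin{introthm}\label{C}
Let $E$ be a homogeneous polystable bundle of even rank $r>n$ on $\PP^n$, $n\geq2$, which is not a sum of line bundles. Then the bundle of special unitary frames of the pull-back of $E$ to $S^{2n+1}$ carries a BHE structure which is not Bismut-flat and whose Riemannian metric is homogeneous. The same holds for $S^2\times S^3\times S^3$. In these examples the potential $f$ is constant and $\cH$ is harmonic.
\end{introthm}

Finally, we consider deformations. K\"ahler Calabi-Yau manifolds have smooth Kuranishi spaces by the Bogomolov-Tian-Todorov theorem. In contrast, BHE manifolds satisfy Murphy's law in the sense of Vakil \cite{Va}.

\begin{introthm}\label{D}
Let $z$ be a complex point of a scheme $\mathcal Z$ of finite type over $\mathbb Z$. There is a compact $2$-connected BHE manifold such that the completed local ring of its Kuranishi space and that of $\mathcal Z_\C$ at $z$ become isomorphic after adjoining finitely many power series variables to each.
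\end{introthm}

In Section \ref{sec:bochner} we prove two Bochner formulas. The second is a weighted version of a vanishing argument of Alexandrov and Ivanov \cite{AI}. In Section \ref{sec:samelson} we reduce the BHE equations on a Samelson bundle to the coupled Hermitian-Einstein system of Garcia-Fern\'andez and Gonz\'alez Molina \cite{GFGM}. This reduction is due to these authors and Streets \cite{GFGMS}, after a Riemannian version in \cite{BH}. We include a short proof in order to fix the signs.

Theorem \ref{A} is proved in Section \ref{sec:necessity}. The main point is that each simple root of $K$ gives a twisted Dolbeault class on $M$, for which the pluriclosed condition forces an exact cancellation in the Bochner formula. Theorem \ref{B} is proved in Section \ref{sec:existence} by a perturbation argument, modelled on those used for the Hull-Strominger system near a K\"ahler Ricci-flat metric \cite{AGF,CPY}. Section \ref{sec:proj} contains the proofs of Theorem \ref{C} and of the Main Theorem, and Section \ref{sec:murphy} that of Theorem \ref{D}. In Section \ref{sec:comparison} we compare our manifolds with the known examples.

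\smallskip

\noindent{\bf Notation.}
Lie algebras are written in gothic letters, and $\{e_i\}$ is a local orthonormal frame. On $1$-forms $J\eta=-\eta\circ J$. We have $d^c=i(\db-\partial)$, so that $\cH=d\omega(J\cdot,J\cdot,J\cdot)$. Ricci forms represent $2\pi c_1$.

We use the Hitchin-Kobayashi correspondence in the following form \cite{LY,LT}: a holomorphic vector bundle on a compact Hermitian manifold admits a Hermitian-Einstein metric if and only if it is polystable for the conformal Gauduchon metric. The Hermitian-Einstein connection is unique, and on a stable bundle the metric is unique up to scale.

\section{Two Bochner formulas}\label{sec:bochner}

For a $2$-form $\beta$ and a form $\psi$, we set $\beta\hook\psi=\frac12\sum\beta(e_i,e_j)\psi(e_i,e_j,\dots)$ and $\Lambda\psi=\omega\hook\psi$. We denote by $\beta^+$ and $\beta^-$ the $J$-invariant and anti-invariant parts of $\beta$, and we put $\delta_\vartheta=\delta+\imath_{\vartheta^\sharp}$. On any Hermitian manifold,
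\[
\vartheta=\Lambda d\omega,\qquad \Lambda\cH=-J\vartheta,\qquad \rho^B=\rho^C+dJ\vartheta,
\]
where $\rho^C$ is the Chern-Ricci form.

\begin{lemma}
Every $2$-form $\beta$ on a Hermitian manifold satisfies
\begin{equation}\label{kahlerid}
J\Lambda d\beta=d^c\Lambda\beta+\delta_\vartheta(\beta^+-\beta^-)-\beta\hook\cH.
\end{equation}
\end{lemma}

\begin{proof}
We may suppose that $\beta(J\cdot,J\cdot)=s\beta$ with $s=\pm1$. Expressing $d\beta$ through $\nabla^+$ and its torsion, we get
\[
\Lambda d\beta(JU)=d\Lambda\beta(JU)+\sum_i(\nabla^+_{e_i}\beta)(Je_i,JU)+\beta((\Lambda\cH)^\sharp,JU)+\sum_{i,k}\beta(e_k,e_i)\cH(e_k,Je_i,JU).
\]
The second term on the right is $s(-\delta\beta+\beta\hook\cH)(U)$, and the third is $-s\beta(\vartheta^\sharp,U)$. As $\cH$ has type $(2,1)+(1,2)$,
\[
\cH=\cH(J\cdot,J\cdot,\cdot)+\cH(J\cdot,\cdot,J\cdot)+\cH(\cdot,J\cdot,J\cdot).
\]
Contracting this identity with $\beta$ shows that the last term is $(1-s)(\beta\hook\cH)(U)$. Adding up gives \eqref{kahlerid}.
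\end{proof}

If $\omega'$ is another Hermitian form, with Lee form $\vartheta'$, then
\begin{equation}\label{Theta}
\rho^B(\omega')=\rho^B(\omega)+d\Theta(\omega'),\qquad \Theta(\omega')\coloneqq J(\vartheta'-\vartheta)-\tfrac12d^c\log\frac{\mathrm{vol}_{\omega'}}{\mathrm{vol}_\omega}.
\end{equation}

\begin{lemma}\label{linearization}
For a real $1$-form $\eta$, the derivative of $2\Theta$ at $\omega$ in the direction $(d\eta)^+$ is $\delta_\vartheta d\eta+d\eta\hook\cH$.
\end{lemma}

\begin{proof}
In the direction of a $(1,1)$-form $\sigma$, the variation of $\vartheta$ is $\Lambda d\sigma-\sigma\hook d\omega$, and $J(\sigma\hook d\omega)=-\sigma\hook\cH$. By \eqref{kahlerid},
\[
2\dot\Theta=2J\Lambda d\sigma+2\sigma\hook\cH-d^c\Lambda\sigma=d^c\Lambda\sigma+2\delta_\vartheta\sigma.
\]
Now take $\sigma=(d\eta)^+$ and eliminate $d^c\Lambda\sigma$ by applying \eqref{kahlerid} to the closed form $d\eta$.
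\end{proof}

For the rest of this section $M$ is compact and BHE. We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the Hermitian $L^2$-product and norm for the measure $e^{-f}\mathrm{vol}_g$. The adjoint of $d$ is $\delta_f=\delta+\imath_{\nabla f}=\delta_\vartheta-2\imath_V$. The fields $V$ and $JV$ preserve $g$ and $f$, so $\cL_V$ and $\cL_{JV}$ are skew-adjoint.

\begin{proposition}
Every real $1$-form $\eta$ satisfies
\begin{equation}\label{bochner1}
\|\nabla^\pm\eta\|^2=\|d\eta\|^2+\|\delta_f\eta\|^2\mp(d\eta\hook\cH,\eta).
\end{equation}
Every $(0,1)$-form $a$ with $\delta_fa=0$ satisfies
\begin{equation}\label{bochner2}
\|\nabla^+a\|^2=2\|\db a\|^2+2i(\cL_{JV}a,a).
\end{equation}
\end{proposition}

\begin{proof}
Since $\nabla^\pm\eta=\nabla^{LC}\eta\mp\frac12\imath_{\eta^\sharp}\cH$, we have
\[
|\nabla^\pm\eta|^2=|\nabla^{LC}\eta|^2\mp\langle d\eta\hook\cH,\eta\rangle+\tfrac14\cH^2(\eta^\sharp,\eta^\sharp).
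\]
Then \eqref{bochner1} follows from \eqref{soliton} and the weighted Bochner formula
\[
\|d\eta\|^2+\|\delta_f\eta\|^2=\|\nabla^{LC}\eta\|^2+((\mathrm{Ric}_g+\nabla^2f)\eta,\eta).
\]

Next, apply \eqref{kahlerid} to $da$ and pair with $a$. As $Ja=ia$ and $\delta_fa=0$, the form $a$ is orthogonal to $du$ and to $d^cu$ for every function $u$. The $(0,1)$-part of $\imath_V(\partial a-\db a)$ equals that of $-i\,\imath_{JV}da$. Therefore
\[
(da\hook\cH,a)=\|\partial a\|^2-\|\db a\|^2-2i(\cL_{JV}a,a).
\]
The right-hand side is real. Substituting it into \eqref{bochner1}, applied to the real and imaginary parts of $a$, we obtain \eqref{bochner2}.
\end{proof}

Let $\fp^\pm$ be the space of $\nabla^\pm$-parallel vector fields. A field $U$ belongs to $\fp^\pm$ precisely when it is Killing and $dU^\flat=\pm\imath_U\cH$. Since $d\cH=0$, such a field preserves $\cH$, hence also $\nabla^\pm$ and $f$. Thus $\fp^+$ is a $J$-invariant Lie algebra, on which $g$ is constant and $\mathrm{ad}$-invariant, and on which $\cH=-g([\cdot,\cdot],\cdot)$. The identity $[U,W]=\nabla^+_UW-\nabla^-_WU$ has two further consequences:
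\begin{enumerate}[$\bullet$]
\item a field $U\in\fp^+$ is holomorphic if and only if $dU^\flat$ has type $(1,1)$;
\item a field $U\in\fp^-$ satisfies $\cL_U=\nabla^+_U$, so it is holomorphic and commutes with $\fp^+$.
\end{enumerate}

\section{Samelson bundles}\label{sec:samelson}

Let $K$ be a compact connected Lie group of even rank, $T$ a maximal torus, and $B\supset T$ a Borel subgroup of $K^\C$. Choose a complex structure $J_\ft$ on $\ft$ and set $S=\exp(\ft^{0,1})[B,B]$. This is a closed simply connected complex subgroup. By the Iwasawa decomposition $K\to K^\C/S$ is a diffeomorphism, and it defines a left-invariant Samelson complex structure on $K$.

Given a holomorphic principal $K^\C$-bundle $\cP$ over a compact complex manifold $X$, its \emph{Samelson bundle} is $M=\cP/S$ (cf.\ \cite{PT}). The projection $\pi:M\to X$ factors as
\[
M\xrightarrow{\ p\ }Y\coloneqq\cP/B\xrightarrow{\ \varpi\ }X.
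\]
Here $\varpi$ is a bundle of flag manifolds, and $p$ is a holomorphic principal bundle for the complex torus $(T,J_\ft)$.

A reduction $P\subset\cP$ of the structure group to $K$ maps diffeomorphically onto $M$. Let $A$ be its Chern connection, with curvature $F$ of type $(1,1)$. The complex structure of $M$ is the lift of that of $X$ on $\ker A$, and the Samelson structure on the vertical space $\fk$. We identify elements of $\fk$ with fundamental vector fields. An $\mathrm{Ad}$-invariant inner product $Q$ on $\fk$ is called \emph{compatible} if $J_\ft$ is $Q$-orthogonal.

\begin{proposition}[cf.\ \cite{GFGMS}]\label{reduction}
Let $g_X$ be a Hermitian metric on $X$ and let $Q$ be compatible. Then the Hermitian metric $g=\pi^*g_X+Q(A,A)$ satisfies
\begin{equation}\label{redformulas}
dd^c\omega=dd^c\omega_X-Q(F\wedge F),\qquad \rho^B=\rho^B_X-d\big(Q(\Lambda_XF,A)\big).
\end{equation}
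In particular, $g$ is BHE provided that, for some central element $z\in\fk$,
\begin{equation}\label{coupled}
\Lambda_XF=z,\qquad \rho_X^B=Q(z,F),\qquad dd^c\omega_X=Q(F\wedge F).
\end{equation}
\end{proposition}

\begin{proof}
We have $\omega=\omega_X+\frac12Q(JA\wedge A)$ and $dA=F-\frac12[A\wedge A]$. The Bismut connection of $(K,Q)$ is the flat connection for which left-invariant fields are parallel, and its torsion is $-Q([\cdot,\cdot],\cdot)$. Differentiating $\omega$ therefore gives
\[
\cH=\cH_X+Q(F\wedge A)-\tfrac16Q(A\wedge[A\wedge A]).
\]
The last two terms make up the Chern-Simons form, and the first formula follows.

For $\xi\in\fk$ we get $\imath_\xi\cH=Q(\xi,dA)=d\xi^\flat$, so the Killing field $\xi$ is $\nabla^+$-parallel. Thus $\nabla^+$ is trivial on the vertical bundle and preserves the horizontal bundle $\pi^*TX$. On the latter it agrees with the Bismut connection of $X$ in horizontal directions. If $U,W$ are horizontal lifts of vector fields on $X$, then $[\xi,U]=0$, so $g(\nabla^+_\xi U,W)=\cH(\xi,U,W)$. Hence
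\begin{equation}\label{horizontal}
\nabla^+|_{\pi^*TX}=\pi^*\nabla^+_X+\Phi_A,\qquad g_X(\Phi_\xi U,W)\coloneqq Q(\xi,F(U,W)).
\end{equation}
The complex trace of $\Phi_\xi$ is $iQ(\Lambda_XF,\xi)$, which gives the second formula.
\end{proof}

The proof applies to any connection with curvature of type $(1,1)$ which induces the complex structure of $M$ in the way described above.

\section{BHE metrics on Samelson bundles over Fano manifolds}\label{sec:necessity}

In this section we prove Theorem \ref{A}, and we keep its hypotheses.

The manifold $Y$ is simply connected and $H^k(Y,\cO)=0$ for $k>0$. For an integral weight $\lambda\in\ft^*$, let $L_\lambda$ be the line bundle on $Y$ whose sections are the functions $u$ on $M$ with $\xi u=i\lambda(\xi)u$ for all $\xi\in\ft$. It has a unique holomorphic structure up to isomorphism. The linear extension of $\lambda\mapsto c_1(L_\lambda)$ is
\[
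c:\ft^*\to H^2(Y,\R),\qquad c(\lambda)=\tfrac1{2\pi}[\lambda(d\theta)],
\]
where $\theta$ is any connection on $p$. The spectral sequence of $p$ shows that the image of $c$ is $\ker p^*$, and that $c$ is injective because $b_1(M)=0$.

Each minimal parabolic subgroup $B_\alpha\supsetneq B$ gives a $\PP^1$-bundle
\[
q_\alpha:Y\to Y_\alpha\coloneqq\cP/B_\alpha.
\]
We label it by the root $\alpha\in\ft^*$ for which $L_\alpha$ is the relative tangent bundle of $q_\alpha$.

\begin{lemma}\label{exactkahler}
The manifolds $Y$ and $Y_\alpha$ carry K\"ahler forms whose classes, pulled back to $Y$, lie in the image of $c$.
\end{lemma}

\begin{proof}
The vertical tangent bundle of $\pi$ is smoothly trivial and $\rho^B=0$. Hence $\pi^*c_1(X)=0$, and $\varpi^*c_1(X)$ lies in the image of $c$. The relative anticanonical bundles of $Y$ and $Y_\alpha$ over $X$ are relatively ample, and they are associated with characters. It suffices to twist them by a high power of the ample bundle $K_X^{-1}$.
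\end{proof}

\subsection{The torus directions}

\begin{lemma}\label{torus}
We have $\ft\subset\fp^+$, and $\ft$ is the centralizer of $JV$ in $\fp^+$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the space of real vector fields $U$ with $U^\flat=a+\bar a$, where $a$ is a $(0,1)$-form with $\db a=0$ and $\delta_fa=0$. It is $J$-invariant, and by Hodge theory its real dimension is $2h^{0,1}(M)$.

Let $\theta_0$ be the $\ft$-component of the Chern connection of any reduction of $\cP$. It is $J$-linear and $d\theta_0$ has type $(1,1)$. For $0\neq\lambda\in(\ft^*)^{0,1}$, the $(0,1)$-form $\lambda(\theta_0)$ is therefore $\db$-closed, and its restriction to a fibre of $p$ is not $\db$-exact. Thus $\dim\mathfrak a\geq\dim\ft$.

We claim that $\cL_{JV}a=0$ for every form $a$ as above, and for this we first make a general observation. Suppose that $U$ and $JU$ are both holomorphic Killing fields. They commute and are divergence-free. By Lemma \ref{exactkahler} there is a K\"ahler form $\omega_0$ on $Y$ with $p^*\omega_0=d\gamma$, and
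\[
\int_Mp^*\omega_0(U,JU)\,\mathrm{vol}_g=\int_M\big(U(\gamma(JU))-JU(\gamma(U))\big)\mathrm{vol}_g=0.
\]
So $U$ is tangent to the fibres of $p$. Being holomorphic, it belongs to $\ft$.

In particular $JV\in\ft$. Since $H^1(Y,\cO)=0$, the Leray sequence of $p$ shows that the $T$-invariant forms $\lambda(\theta_0)$ span $H^{0,1}(M)$. The flow of $JV$ therefore acts trivially on $H^{0,1}(M)$. As it preserves $g$, $J$ and $f$, it fixes the harmonic representatives, which proves the claim.

Now \eqref{bochner2} shows that $\mathfrak a\subset\fp^+$. For $U\in\mathfrak a$, the form $dU^\flat$ has type $(1,1)$, so $U$ and $JU$ are holomorphic Killing fields. By the observation $\mathfrak a\subset\ft$, hence $\mathfrak a=\ft$.

Finally, suppose that $U\in\fp^+$ commutes with $JV$, and let $a=(U^\flat)^{0,1}$. Then $\nabla^+a=0$ and $\cL_{JV}a=0$. Also $\delta_fa=0$, since $U$ and $JU$ are Killing and preserve $f$. By \eqref{bochner2} we have $\db a=0$, that is, $U\in\mathfrak a$.
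\end{proof}

It follows that $Q\coloneqq g|_\ft$ is constant, and that the orthogonal projection $\theta:TM\to\ft$ is a $J$-linear connection with curvature of type $(1,1)$. Moreover, $g=p^*g_Y+Q(\theta,\theta)$ for a Hermitian metric $g_Y$. From now on we use $\theta$ to define the connection and the holomorphic structure of $L_\lambda$.

For $\xi\in\fp^+$ we have $df(J\xi)=0$, and so
\begin{equation}\label{trace}
\Lambda d\xi^\flat=\Lambda\cH(\xi)=\vartheta(J\xi)=-2g(JV,\xi).
\end{equation}
Put $\kappa=-2Q(JV,\cdot)\in\ft^*$. Then $Q(\Lambda_Yd\theta,\cdot)=\kappa$. Applying \eqref{redformulas} to the torus bundle $p$, we obtain
\begin{equation}\label{classes}
c(\kappa)=c_1(Y),\qquad [Q(d\theta\wedge d\theta)]=0\in H^4(Y,\R).
\end{equation}

\subsection{The root directions}

Fix $\alpha$ as above. Define $\alpha^\vee\in\ft$ by letting $\lambda(\alpha^\vee)$ be the degree of $c(\lambda)$ on a fibre of $q_\alpha$. We write $\langle\cdot,\cdot\rangle$ for the inner product on $\ft^*$ dual to $Q$.

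\begin{lemma}\label{weyl}
The form $Q(\alpha^\vee,\cdot)$ is a multiple of $\alpha$, and $\langle\kappa,\alpha\rangle=\langle\alpha,\alpha\rangle$.
\end{lemma}

\begin{proof}
We have $\alpha(\alpha^\vee)=2$, so $\ft^*=\R\alpha\oplus\mathfrak n$, where $\mathfrak n$ is the annihilator of $\alpha^\vee$. Write
\[
Q=t\alpha^2+\alpha\mu+Q'\in S^2\ft^*,\qquad t\in\R,\quad\mu\in\mathfrak n,\quad Q'\in S^2\mathfrak n.
\]
The classes in $c(\mathfrak n)$ are pulled back from $Y_\alpha$. So is $c(\alpha)^2$: if we regard $Y$ as the sphere bundle of an oriented real bundle of rank $3$ on $Y_\alpha$, it is the pull-back of the Pontryagin class. Integrating the second identity in \eqref{classes} along the fibres of $q_\alpha$ therefore gives $c(\mu)=0$. Hence $\mu=0$, which proves the first assertion. The first identity in \eqref{classes} gives $\kappa(\alpha^\vee)=2=\alpha(\alpha^\vee)$, and the second assertion follows.
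\end{proof}

\begin{proposition}\label{rootfield}
The tangent spaces to the fibres of $M\to Y_\alpha$ are spanned by elements of $\fp^+$.
\end{proposition}

\begin{proof}
As $L_{-\alpha}$ is the relative canonical bundle of $q_\alpha$, we have $H^1(Y,L_{-\alpha})=H^0(Y_\alpha,\cO)=\C$. Take a non-zero harmonic representative for the metric $g_Y$ and the weight $e^{-f}$. It is a $(0,1)$-form $a$ on $M$ which vanishes on $\ft$ and satisfies
\[
\cL_\xi a=-i\alpha(\xi)a\quad(\xi\in\ft),\qquad \db a=-i\alpha(\theta)^{0,1}\wedge a.
\]
The function $\delta_fa$ has weight $-\alpha$, and by harmonicity it is orthogonal to all functions of this weight. So $\delta_fa=0$. Since $\alpha(\theta)^{0,1}$ is pointwise orthogonal to $a$, and $\alpha(JV)=-\frac12\langle\kappa,\alpha\rangle$, we have
\[
2\|\db a\|^2=\langle\alpha,\alpha\rangle\|a\|^2,\qquad 2i(\cL_{JV}a,a)=-\langle\kappa,\alpha\rangle\|a\|^2.
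\]
By Lemma \ref{weyl} these two terms cancel in \eqref{bochner2}. Thus $\nabla^+a=0$.

Let $Z\in\fp^+\otimes\C$ be the $(1,0)$-vector field with $g(Z,\cdot)=a$. It is nowhere zero and orthogonal to $\ft$, and $[\xi,Z]=-i\alpha(\xi)Z$ for $\xi\in\ft$. Then $[Z,\bar Z]$ commutes with $\ft$, so it lies in $\ft\otimes\C$ by Lemma \ref{torus}. Since
\[
g([Z,\bar Z],\xi)=g([\xi,Z],\bar Z)=-i\alpha(\xi)|Z|^2,
\]
it is a multiple of $\alpha^\vee$, by Lemma \ref{weyl}.

Let $\sigma$ be the pull-back to $M$ of a K\"ahler form on $Y_\alpha$ as in Lemma \ref{exactkahler}. Then $\sigma=d\gamma$ with $\gamma=\mu(\theta)+p^*\gamma'$, where $\gamma'$ is a $1$-form on $Y$ and $\mu(\alpha^\vee)=0$. As $Z$ is divergence-free,
\[
\int_M\sigma(Z,\bar Z)\,\mathrm{vol}_g=-\int_M\gamma([Z,\bar Z])\,\mathrm{vol}_g=0.
\]
Hence $Z$ is tangent to the fibres of $M\to Y_\alpha$. These have real dimension $\dim\ft+2$, so their tangent spaces are spanned by $\ft$, $\mathrm{Re}\,Z$ and $\mathrm{Im}\,Z$.
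\end{proof}

\subsection{The Hermitian-Einstein metrics}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\fl\subset\fp^+$ be the Lie subalgebra of fields tangent to the fibres of $\pi$. It spans an involutive distribution. On a fibre, identified with $K$, this distribution contains the left-invariant distributions $\ft$ and $\fk\cap\mathfrak b_\alpha$, by Lemma \ref{torus} and Proposition \ref{rootfield}. These generate $\fk$ as a Lie algebra. So $\fl$ trivializes the vertical bundle of $\pi$.

The elements of $\fl$ are vertical Killing fields. They therefore commute with the lift $\tilde U$, orthogonal to the fibres, of any vector field $U$ on $X$. Hence $\pi$ is a Riemannian submersion onto a Hermitian metric $g_X$, and the flow of $\tilde U$ maps fibres isometrically onto fibres.

By the Borel-Weil theorem, a bundle associated with an irreducible representation has the form $E=\varpi_*L_\lambda$. Its smooth sections are the functions $u$ of weight $\lambda$ on $M$ which are annihilated by the $(0,1)$-fields in $(\fl\cap\ft^\perp)\otimes\C$. The formula $D_Uu=\tilde Uu$ defines a connection on $E$, which preserves the $L^2$-product along the fibres. A local section is holomorphic precisely when $D^{0,1}u=0$. Thus $D$ is the Chern connection of the $L^2$-metric.

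Its curvature $R(U,W)$ is the derivative along the vertical field $[\tilde U,\tilde W]-\widetilde{[U,W]}$, which commutes with $\fl$. So $\Lambda_XR$ is the derivative along a vertical field $-z$ which commutes with $\fl$. For $\xi\in\fl$ we have $g([\tilde U,\tilde W],\xi)=-d\xi^\flat(\tilde U,\tilde W)$. If $\{\xi_k\}$ is an orthonormal basis of $\fl$, then \eqref{trace} gives
\[
g(z,\xi)=-2g(JV,\xi)-\tfrac12\sum_k\cH(\xi,\xi_k,J\xi_k).
\]
The right-hand side is constant on $M$. Therefore $z\in\fl$, and $z\in\ft$ by Lemma \ref{torus}. We conclude that $i\Lambda_XR=\lambda(z)\,\mathrm{Id}_E$.

Thus $E$ is Hermitian-Einstein, and it is polystable for the Gauduchon metric conformal to $g_X$. If $b_2(X)=1$, then $\mathrm{Pic}(X)=\mathbb Z$, and the Gauduchon degree is a positive multiple of the usual one.
\end{proof}

\section{BHE metrics from stable bundles}\label{sec:existence}

We now prove Theorem \ref{B}. Let $\omega$ be the BHE form on $X$, and let $Q_0(\xi,\xi')=-\tr(\xi\xi')$ on $\fk$. We solve \eqref{coupled} with $z=0$ and $Q=\epsilon Q_0$, for small $\epsilon>0$. Fix $\tau\in(0,1)$.

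\begin{lemma}\label{bundlemetrics}
For every $\Gamma$-invariant Hermitian form $\omega'$ which is close to $\omega$ in $C^{2,\tau}$, there are Hermitian metrics on the bundles $E_j$, of determinant one, and a real $\Gamma$-invariant $(1,1)$-form $\chi(\omega')$, such that the curvature $F$ of $E$ satisfies
\[
\Lambda_{\omega'}F=0,\qquad dd^c\chi(\omega')=Q_0(F\wedge F).
\]
The map $\chi$ is smooth from $C^{2,\tau}$ to $C^{3,\tau}$. If $\omega'\in C^{k,\tau}$, then the metrics are of class $C^{k+2,\tau}$ and $\chi(\omega')\in C^{k+1,\tau}$.
\end{lemma}

\begin{proof}
Each stable summand has a metric $h$ with $\Lambda_\omega F_h=0$. By the maximum principle $\det h$ is constant, and we normalize it to one. For trace-free Hermitian endomorphisms $s$ of class $C^{4,\tau}$, consider the equation
\[
e^{s/2}\,(i\Lambda_{\omega'}F_{he^s})\,e^{-s/2}=0,
\]
whose left-hand side is trace-free and Hermitian. Its linearization in $s$ at $(\omega,0)$ is $s\mapsto i\Lambda_\omega\db\partial_hs$, which is elliptic of index zero. If $s$ is in the kernel, the maximum principle applied to $\tr s^2$ shows that $s$ is holomorphic. Then $s=0$, since stable bundles are simple. The implicit function theorem gives a solution $s(\omega')$, and Schauder theory gives its regularity.

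The group $\Gamma$ permutes the stable summands of $E$ up to isomorphism. By uniqueness, first of the metrics $h$ and then of the solutions $s(\omega')$, the form $Q_0(F\wedge F)$ is $\Gamma$-invariant.

The curvature of $he^{ts}$ is $F_t=F_0+\db b_t$, where $b_t=e^{-ts}\partial_he^{ts}$. The Bott-Chern formula reads $\frac d{dt}\tr F_t^2=i\,dd^c\tr(sF_t)$. Discarding the term $\db\tr(sb_t)$, which is killed by $dd^c$, we obtain
\[
\tr F_1^2-\tr F_0^2=dd^c\,\mathrm{Re}\int_0^1i\tr\big(sF_0-\db s\wedge b_t\big)\,dt.
\]
The integrand involves only $s$ and its first derivatives. By the hypothesis on $c_2(E)$, the sum of the forms $\tr F_0^2$ over all summands is $dd^c$ of a smooth real $(1,1)$-form. Adding these potentials, changing the sign and averaging over $\Gamma$ gives $\chi(\omega')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\Gamma$-invariant pairs $(\omega',\eta)\in C^{2,\tau}\times C^{3,\tau}$, where $\eta$ is a real $1$-form, consider the system
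\begin{equation}\label{system}
\omega'=\omega+(d\eta)^++\epsilon\chi(\omega'),\qquad 2\Theta(\omega')+d\delta_\vartheta\eta=0.
\end{equation}
Here $\Theta$ and $\delta_\vartheta$ refer to $\omega$, and the equations take values in $\Gamma$-invariant forms of class $C^{2,\tau}$ and $C^{1,\tau}$. For $\epsilon=0$ we have the solution $(\omega,0)$. By Lemma \ref{linearization}, the linearization there is invertible if and only if the operator
\[
L\eta=(\delta_\vartheta d+d\delta_\vartheta)\eta+d\eta\hook\cH=(\delta_fd+d\delta_f)\eta+d\eta\hook\cH+2\cL_V\eta
\]
is invertible on $\Gamma$-invariant forms. It differs from the Hodge Laplacian by $\Gamma$-invariant terms of lower order, so it has index zero on these forms. Since $\cL_V$ is skew-adjoint, \eqref{bochner1} gives
\[
(L\eta,\eta)=\|\nabla^-\eta\|^2.
\]
By the hypothesis on $\Gamma$, the operator $L$ is injective, hence invertible. So \eqref{system} has a solution close to $(\omega,0)$ for every small $\epsilon$.

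This solution is smooth. Indeed, suppose that $\omega'\in C^{k,\tau}$ and $\eta\in C^{k+1,\tau}$ with $k\geq2$, so that $\chi(\omega')\in C^{k+1,\tau}$. The form $\Theta(\omega')$ is affine in the first derivatives of $\omega'$, with coefficients depending smoothly on $\omega'$. We express these derivatives using the first equation. The second equation then becomes a linear second order system for $\eta$, with coefficients and right-hand side in $C^{k,\tau}$. It is elliptic, as its principal part is close to that of $L$. Hence $\eta\in C^{k+2,\tau}$ and $\omega'\in C^{k+1,\tau}$.

The first equation gives $dd^c\omega'=\epsilon Q_0(F\wedge F)$. The second one and \eqref{Theta} give $\rho^B(\omega')=0$. Since $\Lambda_{\omega'}F=0$, Proposition \ref{reduction} provides a BHE metric for every small $\epsilon>0$.
\end{proof}

\section{Samelson bundles over projective spaces}\label{sec:proj}

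Let $n\geq2$ and let $\bE=(E_1,\dots,E_s)$ be holomorphic bundles on $\PP^n$, of ranks $r_j\geq2$. Fix isomorphisms $\det E_j\cong\cO(d_j)$. Let $\cP$ be the bundle of tuples which consist of a non-zero vector $v\in\cO(1)$ and, for each $j$, a frame of $E_j$ with determinant $v^{d_j}$. It is a principal $K^\C$-bundle for
\[
K=\Big\{(t,A_1,\dots,A_s)\in\mathrm U(1)\times\prod\mathrm U(r_j):\det A_j=t^{d_j}\Big\},\qquad \fk=\mathfrak z\oplus\bigoplus\su(r_j),
\]
where the centre $\mathfrak z$ has dimension one. When $K$ has even rank and $J_\ft$ has been chosen, we denote the Samelson bundle by $M(\bE)$. As a smooth manifold it is a principal $\prod\SU(r_j)$-bundle over $S^{2n+1}$, so it is $2$-connected. Each $E_j$ is associated with $\cP$ by an irreducible representation.

\subsection{The homogeneous solutions}\label{sec:homog}

Let $\omega_{FS}\in2\pi c_1(\cO(1))$ be the Fubini-Study form, whose Ricci form is $(n+1)\omega_{FS}$. Suppose that each $E_j$ is homogeneous and polystable, and is not a sum of line bundles. Its Hermitian-Einstein connection is $\SU(n+1)$-invariant by uniqueness, and after averaging so is the metric. We obtain an invariant reduction of $\cP$ with curvature
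\[
F=\omega_{FS}\,z_0+\sum F_j^0,
\]
where $z_0$ is a generator of $\mathfrak z$ and the trace-free curvatures $F_j^0$ are primitive and non-zero. An invariant $4$-form on $\PP^n$ is a multiple of $\omega_{FS}^2$. By the Hodge-Riemann relations,
\[
Q_0(F_j^0\wedge F_j^0)=-c_j\,\omega_{FS}^2,\qquad c_j>0.
\]
Choose positive numbers $k_j$ with $\sum k_jc_j=\frac{n+1}n$. Define $Q$ by $Q(z_0,z_0)=\frac{n+1}n$ and $Q=k_jQ_0$ on $\su(r_j)$.

\begin{proposition}\label{homogeneous}
For every $Q$-orthogonal $J_\ft$, the metric $g=\pi^*g_{FS}+Q(A,A)$ on $M(\bE)$ is BHE. The group $\SU(n+1)\times K$ acts transitively and preserves $g$ and $\cH$, and $\SU(n+1)$ acts holomorphically. If $r_j>n$ for some $j$, then $g$ is not Bismut-flat.
\end{proposition}

\begin{proof}
We have $\Lambda F=nz_0$, $Q(nz_0,F)=(n+1)\omega_{FS}$ and $Q(F\wedge F)=0$, so \eqref{coupled} holds. The assertions on the group action follow from the expressions of $g$ and $\cH$.

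By the equivariance of $F$, the derivative of $\Phi_{\xi'}$ along $\xi$ is $\Phi_{[\xi,\xi']}$, for $\xi,\xi'\in\fk$. So \eqref{horizontal} shows that the Bismut curvature $R(\xi,\xi')$ acts on horizontal vectors as $[\Phi_\xi,\Phi_{\xi'}]+\Phi_{[\xi,\xi']}$. If it vanishes, then $-\Phi$ is at each point a homomorphism $\fk\to\mathfrak u(n)$. When $r_j>n$, such a homomorphism is zero on $\su(r_j)$, which contradicts $F_j^0\neq0$.
\end{proof}

\begin{example}\label{fourfold}
Let $X=\PP^1\times\PP^1$, with $\omega_X=\omega_1+\omega_2$ the sum of the Fubini-Study forms, so that $\rho_X=2\omega_X$. The bundles $\cO(1,1)$ and $\cO(1,-1)\oplus\cO(-1,1)$ define a homogeneous principal bundle for $K=\mathrm U(1)\times\SU(2)$. Its curvature is
\[
F=(\omega_1+\omega_2)z_0+(\omega_1-\omega_2)z_1,
\]
where $z_0$ generates the centre of $\fk$ and $z_1\in\ft\cap\su(2)$. Choose $Q$ so that $z_0,z_1$ are orthonormal, and let $J_\ft z_0=z_1$. Then $\Lambda F=2z_0$, $Q(2z_0,F)=\rho_X$ and $Q(F\wedge F)=0$. We obtain a BHE fourfold on which $\SU(2)^2\times K$ acts transitively, preserving $g$ and $\cH$.

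The circle bundle of $\cO(1,1)$ is $S^2\times S^3$. On it $\cO(1,-1)$ becomes isomorphic to $\cO(2,0)$, so the $\SU(2)$-bundle is pulled back from $S^2$ and is trivial. The fourfold is therefore diffeomorphic to $S^2\times S^3\times S^3$. It is not Bismut-flat, since a compact simply connected Bismut-flat manifold is a Lie group \cite{WYZ} and has $b_2=0$.
\end{example}

In both cases $f$ is invariant under a transitive group, so it is constant, and $\cH$ is harmonic by \eqref{soliton}. Proposition \ref{homogeneous} with $s=1$ and Example \ref{fourfold} thus prove Theorem \ref{C}. Non-flat homogeneous solutions of the Riemannian equations \eqref{soliton} were first found in \cite{PR0}; see also \cite{LW}.

\subsection{Towers of Samelson bundles}\label{sec:towers}

Let $M'=M(\bE')=\cP'/S'$. Since $S'$ is simply connected, its character $t$ has rational powers. These define holomorphic line bundles $\cO(a)$ on $M'$ for $a\in\mathbb Q$, with $\cO(1)$ the pull-back from $\PP^n$. For a bundle $E$ on $\PP^n$ of rank $r$ and degree $d$, we put
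\[
\hat E=\pi^*E\otimes\cO(-d/r),
\]
which has trivial determinant.

Let $\bE=(\bE',\bE'')$. Then $\fk=\fk'\oplus\fk''$, where $\fk''$ is the sum of the factors $\su(r_j)$ which belong to $\bE''$. Suppose that $J_\ft$ is the direct sum of the given structure on $\ft'$ and a structure on $\ft''$. Then $S=S'\times S''$, and $S'$ acts on the frames of $E_j\in\bE''$ by the scalar $t^{d_j/r_j}$. Hence $M(\bE)$ is the Samelson bundle over $M'$ associated with the bundles $\hat E_j$, for $E_j\in\bE''$.

\begin{lemma}\label{pullback}
Let $g$ be a BHE metric on $M'$. If $E$ is polystable, then $\hat E$ is a direct sum of stable bundles with trivial determinant. If $\pi^*\omega_{FS}^2$ is $dd^c$-exact, then $c_2(\hat E)=0$ in Bott-Chern cohomology for every $E$.
\end{lemma}

\begin{proof}
A Hermitian metric on $E$ induces a metric of determinant one on $\hat E$, with curvature $\pi^*F^0$. By the $dd^c$-lemma on $\PP^n$, the form $\tr(F^0\wedge F^0)$ is a multiple of $\omega_{FS}^2$ up to a $dd^c$-exact form. This proves the second assertion.

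For the first one we may suppose that $E$ is stable, since all its summands have the same slope. By Theorem \ref{A}, $\pi$ is a Riemannian submersion onto a Hermitian metric $g_X$. The bundle $E$ has a Hermitian-Einstein metric for $g_X$, and then $\Lambda_g\pi^*F^0=0$. So $\hat E$ is polystable. It is also simple, because $H^0(M',\End\hat E)=H^0(\PP^n,\End E)$. Hence it is stable.
\end{proof}

\begin{lemma}\label{fields}
Suppose that all the bundles in $\bE$ are simple.
\begin{enumerate}[$(1)$]
\item The projection $H^0(Y,T_Y)\to H^0(\PP^n,T_{\PP^n})=\mathfrak{sl}(n+1,\C)$ is injective, and the flow of any field in its image preserves the isomorphism class of each $E_j$.
\item For every BHE metric on $M(\bE)$, the projection $\fp^-\to H^0(Y,T_Y)$ is well defined and injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bott's theorem \cite{Bo},
\begin{equation}\label{direct}
\varpi_*T_{Y/\PP^n}=\bigoplus\End_0E_j,\qquad R^k\varpi_*T_{Y/\PP^n}=0\quad(k>0).
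\end{equation}
So $Y$ has no non-zero vertical holomorphic field. The flow of a holomorphic field on $Y$ preserves every line bundle, since $H^1(Y,\cO)=0$, and each $E_j$ is the direct image of a line bundle. This proves (1).

An element of $\fp^-$ is holomorphic and commutes with $\ft\subset\fp^+$, so it descends to $Y$. If it descends to zero, it lies in $\ft$. It is then parallel for both $\nabla^+$ and $\nabla^-$, hence for $\nabla^{LC}$, and it vanishes because $b_1(M(\bE))=0$.
\end{proof}

\subsection{The manifold $M_n$}

Let $\Pi\subset H^0(\PP^n,\cO(2))$ be the span of the squares of a system of homogeneous coordinates. Define a bundle $N_\Pi$ of rank $n$ by
\begin{equation}\label{N}
0\to\cO(-2)\to\Pi^*\otimes\cO\to N_\Pi\to0.
\end{equation}
It is stable by the criterion of Bohnhorst and Spindler \cite{BS} for bundles of rank $n$ with a resolution of length one by sums of line bundles; here the criterion only asks that the slope $2/n$ be positive. Since $H^0(N_\Pi)=\Pi^*$, the sequence \eqref{N}, and hence $\Pi$, is determined by $N_\Pi$. Thus the elements of $\mathfrak{sl}(n+1,\C)$ whose flows preserve $N_\Pi$ are the diagonal matrices in the given coordinates.

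Choose two coordinate systems whose diagonal subalgebras intersect trivially, and let $\Pi,\Pi'$ be the corresponding subspaces. Choose also a finite subgroup $\Gamma\subset\SU(n+1)$ which acts irreducibly on $\C^{n+1}$. Writing $\cT=T_{\PP^n}$, we put
\[
\bE_0=\big(\cT,\ \End_0\cT,\ (\gamma^*N_\Pi,\gamma^*N_{\Pi'})_{\gamma\in\Gamma}\big).
\]

\begin{proposition}\label{base}
For a suitable $J_\ft$, the manifold $M_n\coloneqq M(\bE_0)$ has a BHE metric with $\fp^-=0$, and $\pi^*\omega_{FS}^2$ is $dd^c$-exact on $M_n$.
\end{proposition}

\begin{proof}
The bundles $\cT$ and $\End_0\cT$ are irreducible homogeneous bundles, so they are stable \cite{Ra}. Exactly one of their ranks $n$ and $n^2-1$ is odd; call it $r_j$. Then both $\su(r_j)$ and the complementary ideal of $\fk$ have even rank. We apply Proposition \ref{homogeneous} with a structure $J_\ft$ which preserves this splitting, and obtain a BHE metric on $M'=M(\cT,\End_0\cT)$.

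If we double $k_j$, the inner product remains compatible. By \eqref{redformulas}, the resulting Hermitian form $\omega'$ on $M'$ satisfies $dd^c\omega'=k_jc_j\,\pi^*\omega_{FS}^2$. So $\pi^*\omega_{FS}^2$ is $dd^c$-exact on $M'$, and on every complex manifold which fibres holomorphically over $M'$.

The group $\Gamma$ acts on $M'$ by holomorphic isometries. By Schur's lemma it fixes no non-zero element of $\mathfrak{sl}(n+1,\C)$, and so by Lemma \ref{fields} it fixes no non-zero element of $\fp^-$. It permutes the remaining bundles in $\bE_0$. There is an even number of these, all of rank $n$. By Lemma \ref{pullback}, Theorem \ref{B} applies to them over $M'$, and gives a BHE metric on $M(\bE_0)$. Finally, $\fp^-=0$ for this metric by Lemma \ref{fields} and the choice of $\Pi$ and $\Pi'$.
\end{proof}

\subsection{The correspondence}

\begin{proof}[Proof of the Main Theorem]
By Section \ref{sec:towers}, we have $M_E=M(\bE_0,E)$ if $r$ is odd and $M_E=M(\bE_0,E,E)$ if $r$ is even. In particular, $M_E$ is $2$-connected.

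Let $\omega$ be the BHE form on $M_n$, and choose any metric of determinant one on $\hat E$. By Lemma \ref{pullback} and Proposition \ref{base}, the curvature of the principal $K$-bundle satisfies $Q_0(F\wedge F)=dd^c\chi$ for a real $(1,1)$-form $\chi$. For small $\epsilon>0$ the form $\omega+\epsilon\chi$ is positive. By \eqref{redformulas}, together with $Q=\epsilon Q_0$ it defines a pluriclosed metric on $M_E$. This proves (1).

If $E$ is polystable, then Lemma \ref{pullback} and Proposition \ref{base} show that Theorem \ref{B} applies over $M_n$, with trivial $\Gamma$. So $M_E$ has a BHE metric. Conversely, suppose that $M_E$ has a BHE metric. It is a Samelson bundle over $\PP^n$ with $b_1=0$, and $E$ is associated with an irreducible representation. Hence $E$ is polystable by Theorem \ref{A}.
\end{proof}

\section{Singularities of the Kuranishi spaces}\label{sec:murphy}

We call two deformation functors \emph{equivalent} if they are connected by a chain of smooth morphisms. Their hulls then become isomorphic after adjoining power series variables. Vakil \cite[Main Theorem 1.1]{Va} proved that, up to smooth morphisms, every singularity of finite type over $\mathbb Z$ occurs on the Hilbert scheme of smooth surfaces in $\PP^5$. In view of the Main Theorem, Theorem \ref{D} therefore follows from the next two propositions.

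The first one uses kernel bundles. The idea of proving their stability by restriction to curves is taken from \cite{ELM}, and their deformations were compared with those of the original bundle in \cite{FM}. We need the following theorem of Butler \cite[Theorem 1.2]{Bu}: if $G$ is a stable bundle of slope greater than $2\mathsf g$ on a smooth curve of genus $\mathsf g\geq2$, then the kernel of $H^0(G)\otimes\cO\to G$ is stable.

\begin{proposition}
For every smooth surface $\Sigma\subset\PP^5$ there is a stable bundle $E$ of odd rank $r\geq3$ on $\PP^5$ such that $\Def(E)$ is equivalent to the local Hilbert functor of $\Sigma$.
\end{proposition}

\begin{proof}
Consider an exact sequence of coherent sheaves
\begin{equation}\label{syzygy}
0\to\cF'\to\cO(-l)^k\to\cF\to0
\end{equation}
and its local Quot functor. The morphism from this functor to $\Def(\cF)$ is smooth if $H^1(\cF(l))=0$, since the surjection then lifts to any deformation of $\cF$. Likewise, the morphism to $\Def(\cF')$ is smooth if $\Ext^1(\cF',\cO(-l))=0$, since the injection lifts and its cokernel remains flat. The latter group embeds in
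\[
\Ext^2(\cF,\cO(-l))\cong H^3(\cF(l-6))^*.
\]
Taking $\cF=\cO_\Sigma$, $l=0$ and $k=1$, we see that the Hilbert functor is equivalent to $\Def(\mathcal I_\Sigma)$. In general, $\Def(\cF)$ and $\Def(\cF')$ are equivalent when $l$ is large.

Let $C$ be a smooth plane quintic disjoint from $\Sigma$; it has genus $6$. Suppose that $\cF$ is locally free near $C$, and that $\cF|_C$ is stable, of odd rank $r$ and degree $d$. This holds for $\cF=\mathcal I_\Sigma$. For large $l$, the sheaf $\cF(l)$ is globally generated and the map $H^0(\cF(l))\to H^0(\cF(l)|_C)$ is surjective. The target has dimension $k=d+5rl-5r$.

A general $k$-dimensional subspace of $H^0(\cF(l))$ maps isomorphically onto the target. By a dimension count, it also generates $\cF(l)$ once $k\geq5+\max_x\dim\cF(x)$. We obtain a sequence \eqref{syzygy} in which $\cF'$ is locally free near $C$, and $\cF'|_C$ is stable by Butler's theorem. Its rank $d+5rl-6r$ is odd for a suitable parity of $l$.

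We apply this step twice, starting from $\mathcal I_\Sigma$. As $\mathcal I_\Sigma$ has local projective dimension at most $2$, the result is a vector bundle $E$. It has odd rank $r\geq3$, and $E|_C$ is stable. A proper saturated subsheaf of $E$ is a subbundle outside a set of codimension two. A general translate $C'$ of $C$ under $\mathrm{PGL}(6,\C)$ avoids this set, and $E|_{C'}$ is stable because stability is an open condition. Comparing slopes on $C'$ shows that $E$ is stable.
\end{proof}

\begin{proposition}
If $E$ is a stable bundle of odd rank $r\geq3$ on $\PP^5$, then $\Def(M_E)$ is equivalent to $\Def(E)$.
\end{proposition}

\begin{proof}
Let $\bE=(\bE_0,E)$, $M=M(\bE)$ and $\mathcal D=\prod_{E_j\in\bE}\Def(E_j)$.

We first check that $H^2(\End E_j)=0$ for $E_j\in\bE_0$. For $\cT$ and $\End_0\cT$, the bundle $\End E_j$ is a direct summand of $\cT^{\otimes2}\otimes(\cT^*)^{\otimes2}$. The irreducible summands of this bundle have highest weights $a_1\geq\dots\geq a_5\geq-2$ with $\sum a_i=0$. The sequence $(a_1+5,\dots,a_5+1,0)$ has at most one inversion, so by Bott's theorem they have no cohomology in degrees $\geq2$. For $N=N_\Pi$, the sequence \eqref{N} gives $H^1(N(2))=H^2(N)=0$, and we use
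\[
0\to\End N\to\Pi\otimes N\to N(2)\to0.
\]
Thus $\mathcal D$ is equivalent to $\Def(E)$.

Next, consider the morphism $\mathcal D\to\Def(Y)$. By \eqref{direct}, its tangent and obstruction maps are the natural maps $H^k(T_{Y/\PP^5})\to H^k(T_Y)$ for $k=1,2$. Since $H^1(Y,\varpi^*\cT)=H^1(\PP^5,\cT)=0$, the first is surjective and the second is injective. So $\mathcal D\to\Def(Y)$ is smooth.

Let $\mathcal J$ be the smooth functor of deformations of the subspace $\ft^{0,1}\subset\ft\otimes\C$. The construction of Samelson bundles defines a morphism $\mathcal D\times\mathcal J\to\Def(M)$, and it remains to show that it is smooth. The sheaf $R^1p_*\cO_M$ is trivial, and $H^0(T_Y)=0$ by Lemma \ref{fields}. The Leray sequence then shows that
\[
p^*:H^k(Y,T_Y)\to H^k(M,p^*T_Y)
\]
is bijective for $k=1$ and injective for $k=2$. Since $H^1(Y,\cO)=H^2(Y,\cO)=0$, it also shows that $H^1(M,T_{M/Y})$ restricts isomorphically onto the space of infinitesimal deformations of a fibre of $p$, which is the tangent space of $\mathcal J$. From the exact sequence
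\[
H^1(M,T_{M/Y})\to H^1(M,T_M)\to H^1(M,p^*T_Y)
\]
we see that $\mathcal D\times\mathcal J\to\Def(M)$ is surjective on tangent spaces.

Finally, take an element of $\mathcal D\times\mathcal J$ over an Artin ring, and suppose that the induced deformation of $M$ lifts along a small extension. The element defines a deformation of the map $p$. So the obstructions to lifting the deformations of $M$ and of $Y$ have the same image in $H^2(M,p^*T_Y)$. By injectivity, the deformation of $Y$ lifts. Since $\mathcal D\to\Def(Y)$ and $\mathcal J$ are smooth, the element itself lifts. Together with the surjectivity on tangent spaces, this proves smoothness.
\end{proof}

\section{Comparison with other compact BHE manifolds}\label{sec:comparison}

Suppose that $E$ is simple. By Lemma \ref{fields}, every holomorphic vector field on $M_E$ lies in $\ft$. The identity component of the automorphism group of $M_E$ is therefore a compact complex torus, which acts freely.

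If $E$ is stable, it follows that the BHE manifold $M_E$ has no holomorphic factor among the examples recalled in the Introduction. Indeed, compact K\"ahler manifolds, the threefolds of \cite[Theorem 3]{ALLR} and $S^1\times S^2\times S^3$ have $b_2>0$. Compact simply connected Bismut-flat manifolds, and the structures on $S^3\times S^3$ found in \cite{ALL,PR}, carry non-trivial holomorphic vector fields with zeros.

There are also simple bundles which are not stable, for instance in rank three on $\PP^2$ \cite[Ch.~II, \S1]{OSS}. For such a bundle, $M_E$ is a $2$-connected pluriclosed manifold whose connected automorphism group is a compact torus, and which admits no BHE metric.

\end{document}
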